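\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\LWE}{\mathrm{LWE}}
\newcommand{\Pre}{\textsc{Pre}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Maj}{Maj}

\title{The Pseudorandomness of Goldreich's Generator\\ from Learning with Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

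\begin{document}
\maketitle

\begin{abstract}
Goldreich's generator computes each output bit by applying a fixed predicate to a random tuple of seed positions. It is the main candidate for a pseudorandom generator with polynomial stretch and small locality, and its security has so far been an assumption of its own. We prove that it is secure for explicit predicates of growing locality, by a reduction from learning with errors (LWE) with polynomial modulus. For seeds of length $n$, the reduction gives the following.
\begin{itemize}
\item \textit{Boolean seeds}: If LWE is exponentially hard, the generator is secure with superpolynomial stretch at locality $\log n\cdot\poly(\log\log n)$. If LWE is only polynomially hard, it is secure at locality $n^{\epsilon}$ for every $\epsilon>0$.
\item \textit{Sublogarithmic locality}: If LWE is exponentially hard, the generator over an alphabet of polylogarithmic size is secure with superpolynomial stretch when each output reads $(\log\log n)^{2+o(1)}$ seed bits. Hardness $2^{d^\beta}$ in dimension $d$, for any $\beta>1/2$, already gives locality $o(\log n)$.
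\end{itemize}
To our knowledge, no generator with polynomial stretch and locality $o(\log n)$ was previously known from a lattice assumption. The main step converts three noisy linear equations modulo a power of two into one noiseless Boolean equation, with no statistical error and with a modulus polynomial in the size of the noise.
\end{abstract}

\section{Introduction}

We study the random local functions introduced by Goldreich \cite{Gol00}. Fix a predicate $P:\Sigma^K\to\{0,1\}$ and draw $m$ random $K$-tuples $S_1,\dots,S_m$ of elements of $[n]$. These tuples form a public hypergraph, and a seed $x\in\Sigma^n$ is mapped to $(P(x_{S_1}),\dots,P(x_{S_m}))$. The question is whether, for a suitable $P$ and $m$ polynomially larger than $n$, the output looks random. Our main result is a reduction showing that it does if LWE is hard. This places the generator on an assumption that is supported by worst-case lattice problems.

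Local generators with polynomial stretch are used in secure computation with small overhead \cite{IKOS08}, fast pseudorandom functions \cite{AR16}, indistinguishability obfuscation \cite{JLS21} and hardness of learning \cite{DV21}. The evidence for Goldreich's candidate consists of lower bounds against linear tests, algebraic attacks, statistical algorithms and semidefinite programs \cite{AL18,FPV15,OW14,KMOW17}, together with reductions from the one-wayness of the same ensemble \cite{App13}. Several of these lower bounds use only the expansion of the hypergraph. It is now known that expansion does not imply security \cite{OST19,BLRS26,HS26}, which strengthens the case for a reduction from a standard problem.

Even if the construction is left free, small locality is difficult to obtain. One can cut the seed into keys for a pseudorandom function and evaluate each key many times. A key that resists all $\poly(n)$-time attacks has $\omega(\log n)$ bits, so this approach stops above logarithmic locality however strong the assumption is. Our objectives are (1) to prove security for Goldreich's own ensemble, with uniform seed and uniform hyperedges, and (2) to go far below this logarithmic barrier.

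We do not reach constant locality, which several of the applications above require. Also, at locality $\poly(\log\log n)$ the security we prove is only quasipolynomial. Both limitations are discussed in Sections \ref{sec:statements} and \ref{sec:open}.

\subsection{Overview of Main Results}

We state the results here under exponential hardness of LWE, as assumed for example in \cite{BBTV24}. Section \ref{sec:statements} gives the general tradeoff.

\begin{theorem}[Simplified Main Result]\label{thm:simple}
Suppose that LWE in dimension $d$, with the polynomial modulus of Section \ref{sec:problems}, requires circuits of size $2^{\Omega(d)}$. Let $n$ range over powers of two, and let $h=h(n)\le\log n$ tend to infinity arbitrarily slowly. For an explicit predicate of each of the following two kinds, Goldreich's generator with $n^{\Omega(h)}$ outputs is secure against circuits of size $n^{\Omega(h)}$.
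\begin{enumerate}
\item The alphabet is $\{0,1\}$ and the locality is $O(h\log n\,(\log\log n)^3)$.
\item The alphabet is $\{0,1\}^r$ with $r=O(\log\log n)$, and each output reads $O(h\log\log n)$ symbols, hence $O(h(\log\log n)^2)$ bits.
\end{enumerate}
\end{theorem}

The second generator is an ordinary Boolean function of $nr$ uniform bits. Both predicates form three sums $u_1,u_2,u_3$ of their inputs modulo $q=2^r$ and then apply the function
\begin{equation}\label{eq:F}
F(u_1,u_2,u_3)=\Maj\big(\phi(u_1),\phi(u_2),\phi(u_3)\big),\qquad \phi(u)=\text{the top bit of }(2u^2+u\bmod q).
\end{equation}

\subsection{Overview of Reduction Techniques}

\paragraph{Storing a linear equation in a hyperedge} The reduction defines the seed as a masked function of the LWE secret $s$. The three sums of a hyperedge $S$ then take the form $A(S)s+\kappa(S)$, where $A(S)$ and $\kappa(S)$ are known. Given a uniform matrix $A$, we sample a uniform hyperedge with $A(S)=A$. Over a larger alphabet each index of $S$ stores $\Theta(\log n)$ bits of $A$, although the predicate reads only $r$ bits there. This is the source of the small locality. Over the Boolean alphabet we write the entries of $A$ as random binary expansions whose digits are signed counts of indices.

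\paragraph{Removing the noise} LWE reveals the three sums only approximately, while the generator is deterministic. The usual remedy is to round \cite{BPR12}. Rounding errs with probability about the noise divided by $q$, so it needs $q>m$, and then a single symbol has more than $\log n$ bits. Discarding the samples near a rounding boundary does not help, because the hyperedges that remain are not uniform.

We instead multiply each triple of samples by a hidden invertible matrix $H$. The coefficients stay uniform and the noise $e$ becomes $He$. By rejection sampling we arrange that the three sums equal $c+He$ for a point $c$ of our choice. It is then enough to find a distribution on $(c,H)$ such that $c+He$ is exactly uniform and $F(c+He)=F(c)$ always holds. In other words, we need an exact fractional decomposition of each level set of $F$ into affine images of the noise distribution.

\paragraph{The choice of $F$} An interval has no such decomposition, since a progression centered at its endpoint leaves it. Along a progression $c+he$, however, the value $2u^2+u$ traces a parabola. For a suitable $h$ this parabola has its vertex near $e=0$ and opens into the correct half of $\ZZ_q$. This lets us put mass on boundary points and gives an approximate decomposition for $\phi$. The majority makes it exact. Wherever two coordinates agree, the third is unconstrained, and shearing the noise into that coordinate cancels any small error.

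\subsection{Related Work}

\paragraph{Local generators} Constant locality with sublinear stretch follows from standard assumptions \cite{AIK06}, and linear stretch follows from an assumption on sparse codes \cite{AIK08}. Polynomial stretch has been obtained from the one-wayness of random local functions \cite{App13}. Under sparse LPN it is known for generators whose seed is structured rather than uniform \cite{RVV24,ABCM25}.

\paragraph{Sparse and binary forms of LWE} Jain, Lin and Saha \cite{JLS24} and Bangachev, Bresler, Tiegel and Vaikuntanathan \cite{BBTV24} reduce LWE to sparse \emph{noisy} equations. Section \ref{sec:word} follows \cite{BBTV24} in storing the equation in the support and masking the secret. Binary decompositions of LWE samples appear in \cite{BLMR13}. Section \ref{sec:bit} samples an expansion of a uniform residue with prescribed digit distributions through a Fourier bound and rejection sampling, a technique of Boix-Adser\`a, Brennan and Bresler \cite{BBB19}. The hardness of binary secrets is due to \cite{GKPV10,BLPRS13,Mic18}. We include a version of Micciancio's proof in order to have exponentially small error terms.

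\paragraph{Noiseless problems from LWE} Ding, Jain and Komargodski \cite{DJK26} construct low-depth pseudorandom functions from LWE with polynomial modulus. Qian \cite{Qia26} obtains pseudorandomness in $\mathsf{TC}^0$ by applying affine maps to LWE samples so that the noise spreads over a fiber of a public function. This is the closest earlier work to Section \ref{sec:cover}, and the use of affine maps for this purpose appears there. Our application needs an exact decomposition on three coordinates modulo a power of two, which we prove directly. Vardi \cite{Var26} derives the hardness of learning juntas and decision trees from subexponential LWE. There the function is local in its public input, whereas ours is local in the secret seed.

\subsection{Notation and Preliminaries}

We write $\ZZ_q=\ZZ/q\ZZ$, $\RR_q=\RR/q\ZZ$, and $\ee_j$ for the $j$th unit vector. The distance from $z\in\RR/\ZZ$ to $0$ is $\|z\|$, and $\log$ is to base two. Two distributions are \emph{$T$-indistinguishable} if every circuit of size at most $T$ has advantage at most $1/T$ between them. Implied constants are absolute unless they come from a hardness assumption, and $d$ is sufficiently large. As usual, reals and probabilities are handled to $\poly(d)$ bits. This changes each sample by at most $2^{-d}$ in total variation, which is absorbed by our error terms.

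\section{Problem Formulations and Security Theorems}

\subsection{The Generator and the Hardness Assumption}\label{sec:problems}

\begin{definition}
Let $P:\Sigma^K\to\{0,1\}$. Let $S_1,\dots,S_m$ be independent uniform ordered $K$-tuples of distinct elements of $[n]$, and let $x\in\Sigma^n$ be uniform. Goldreich's generator with parameters $(P,n,m)$ is \emph{$t$-secure} if $(S_i,P(x_{S_i}))_{i\le m}$ is $t$-indistinguishable from $(S_i,b_i)_{i\le m}$, where the $b_i$ are independent uniform bits.
\end{definition}

For a dimension $d$, let $q=2^r$ be the least power of two that is at least $d^{400}$, and let $\sigma=2\sqrt d$. We have not optimized the exponent.

\begin{definition}
For a uniform secret $s\in\ZZ_q^d$, an $\LWE_d$ sample is $(a,\ip{a,s}+e)\in\ZZ_q^d\times\RR_q$, with $a$ uniform and $e\sim\cN(0,\sigma^2)$. For $T\le2^d$, we say that $\LWE_d$ is \emph{$T$-hard} if $T$ samples with a common secret are $T$-indistinguishable from uniform.
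\end{definition}

These parameters lie in the range of the quantum reductions from worst-case lattice problems with polynomial approximation factors \cite{Reg09,PRS17}. Our proofs use only the hardness of $\LWE_d$.

\paragraph{The predicates} Let $k=O(d\log d)$ be the least power of two that is at least $2r(d+1)+4d$, and let $w=\lceil k\ln k\rceil$. The Boolean predicate has $3rw$ inputs $x_{i,l,p}$ and is given by
\[
P_{\rm bit}(x)=F(u_1,u_2,u_3),\qquad u_i=\sum_{l=0}^{r-1}2^l\sum_{p=1}^{w}x_{i,l,p}\bmod q .
\]
For $n\ge q^2$, let $\ell=\lfloor(\log n)/2r\rfloor$ and $w'=4\lceil d/\ell\rceil$. The second predicate has $3w'$ inputs $x_{i,p}\in\ZZ_q$ and is given by
\[
P_{\rm word}(x)=F(u_1,u_2,u_3),\qquad u_i=\sum_{p=1}^{w'}x_{i,p}\bmod q .
\]

\subsection{Security of Goldreich's Generator}\label{sec:statements}

There is an absolute constant $\gamma>0$ for which the following two theorems hold.

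\begin{theorem}[Boolean seeds]\label{thm:bit}
Suppose that $\LWE_d$ is $T$-hard, that $n$ is a power of two with $q^2\le n\le T^\gamma$, and that $m\le T^\gamma$. Then the generator $(P_{\rm bit},n,m)$ is $T^\gamma$-secure. Its locality is $O(d\log^3d)$.
\end{theorem}

\begin{theorem}[Seeds over $\ZZ_q$]\label{thm:word}
Under the same hypotheses, the generator $(P_{\rm word},n,m)$ is $T^\gamma$-secure. Each output reads $O(1+d\log d/\log n)$ symbols of $r=O(\log d)$ bits each.
\end{theorem}

Theorem \ref{thm:simple} is the case $T=2^{\Omega(d)}$ and $d=\lceil h\log n\rceil$. Weaker assumptions give the next two corollaries. For the first take $d=\lceil(\log n\log\log n)^{1/\beta}\rceil$, and for the second take $d=\lceil n^\delta\rceil$ with $\delta=\min(\epsilon/2,10^{-3})$.

\begin{corollary}[Subexponential hardness]
Suppose that $\LWE_d$ is $2^{d^\beta}$-hard for a constant $\beta\in(0,1)$. Then both generators are $n^{\omega(1)}$-secure with $n^{\omega(1)}$ outputs. The Boolean generator has locality $(\log n)^{1/\beta+o(1)}$. Each output of the second reads $(\log n)^{1/\beta-1+o(1)}$ bits, which is $o(\log n)$ if $\beta>1/2$.
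\end{corollary}

\begin{corollary}[Polynomial hardness]
Suppose that $\LWE_d$ is $d^{\omega(1)}$-hard. For every $\epsilon>0$, the Boolean generator with locality at most $n^\epsilon$ is $n^{\omega(1)}$-secure with $n^{\omega(1)}$ outputs.
\end{corollary}

\paragraph{Discussion of the arity} Among $O(n^{K/2})$ random hyperedges two are likely to coincide, and this breaks the generator. So $n^{\Omega(h)}$ outputs require arity $\Omega(h)$, and the second part of Theorem \ref{thm:simple} is optimal in arity up to a factor $O(\log\log n)$.

\paragraph{Discussion of the security level} A hyperedge has at most $K\log n$ bits of entropy, and our reduction stores a whole vector of $\ZZ_q^d$ in it. Hence it needs $K\log n\ge d\log q$. Superpolynomial security needs $d=\omega(\log n)$, so a reduction of this form cannot give constant arity, or security beyond $n^{O(K)}$.

\section{Reduction from LWE to Goldreich's Generator}

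This section proves Theorems \ref{thm:bit} and \ref{thm:word} in four steps.
\begin{enumerate}
\item Pass to LWE with bounded integer noise and a uniform or binary secret.
\item Reduce this problem to the generator, given an affine encoding of the predicate.
\item Construct an affine encoding of $P_{\rm word}$.
\item Construct an affine encoding of $P_{\rm bit}$.
\end{enumerate}
Throughout, $M$ is the largest power of two that is at most $d^3$, so that $q\ge M^{128}$. We assume that $n\ge q^2$ is a power of two.

\subsection{Reduction to Bounded Noise}

Let $\chi_0$ be a distribution on the integers in $[-M/4,M/4]$, and let $s\in\ZZ_q^D$. A \emph{bounded-noise sample} is a pair $(a,b)\in\ZZ_q^D\times\ZZ_q$ with $\ip{a,s}=b+e_0$, where $a$ is uniform and $e_0\sim\chi_0$ is independent of $a$.

\begin{lemma}\label{lem:bounded}
There is an absolute constant $C$ such that the following holds. Let the secret $s$ be either
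\begin{enumerate}
\item[(i)] uniform in $\ZZ_q^d$, or
\item[(ii)] uniform among the vectors of weight $k/2$ in $\{0,1\}^k$.
\end{enumerate}
In each case there is a distribution $\chi_0$, not depending on $s$, such that if $\LWE_d$ is $T$-hard and $(Ntd)^C\le T$, then circuits of size $t$ distinguish $N$ bounded-noise samples from uniform with advantage $O(N/T)$.
\end{lemma}

The proof is standard and is given in Appendix \ref{app:binary}.

\subsection{Reduction to a Predicate with an Affine Encoding}

The reduction relies on the following theorem, whose proof is deferred to Section \ref{sec:cover}.

\begin{theorem}[Exact noise removal]\label{thm:cover}
Let $M$ and $q\ge M^{128}$ be powers of two, with $M$ larger than an absolute constant. Let $\chi_0$ be any distribution on the integers in $[-M/4,M/4]$, and let $\chi$ be its convolution with the uniform distribution on $\{-M/2,\dots,M/2-1\}$. There is a distribution $\Lambda$ on $\ZZ_q^3\times\mathrm{GL}_3(\ZZ_q)$ such that, for independent $(c,H)\sim\Lambda$ and $e\sim\chi^{\otimes3}$,
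\[
c+He\text{ is uniform on }\ZZ_q^3\qquad\text{and}\qquad F(c+He)=F(c)\text{ almost surely.}
\]
Moreover, $F(c)$ is a uniform bit.
\end{theorem}

The support of $\Lambda$ has at most $q^{12}=\poly(d)$ points, so a circuit of size $\poly(d)$ can sample from it.

\begin{definition}\label{def:enc}
Fix a predicate $P:\Sigma^K\to\{0,1\}$ and one of the two secret distributions of Lemma \ref{lem:bounded}, on $\ZZ_q^D$. An \emph{affine encoding} assigns to every mask $y\in\Sigma^n$ a map $s\mapsto x(s)\in\Sigma^n$, maps $A:[n]^K\to\ZZ_q^{3\times D}$ and $\kappa:[n]^K\to\ZZ_q^3$, and a randomized procedure $\Pre$. They must be computable from $y$ by circuits of size $\poly(n)$ and satisfy the following.
\begin{enumerate}
\item[(E1)] For each fixed $s$, the seed $x(s)$ is uniform when $y$ is uniform.
\item[(E2)] For all $y$, $s$ and $S\in[n]^K$, we have $P(x(s)_S)=F(A(S)s+\kappa(S))$.
\item[(E3)] For every $y$, the procedure $\Pre(A')$ either fails or returns $S$ with $A(S)=A'$. If $A'$ is uniform, it succeeds with probability at least $q^{-9}$, and conditionally on success $S$ is within $O(2^{-d})$ of uniform on $[n]^K$ in total variation.
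\end{enumerate}
\end{definition}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm} \textsc{Trial}

\smallskip
\textit{Inputs}: a mask $y$, and three fresh samples arranged as $(A_0,b_0)\in\ZZ_q^{3\times D}\times\ZZ_q^3$.
\begin{enumerate}
\item Set $b=b_0-U$, where $U$ is uniform on $\{-M/2,\dots,M/2-1\}^3$.
\item Draw $(c,H)\sim\Lambda$ and compute $S=\Pre(HA_0)$. Reject if $\Pre$ fails or if $S$ has a repeated entry.
\item If $Hb+\kappa(S)=c$, accept and output $(S,F(c))$. Otherwise reject.
\end{enumerate}
\end{minipage}}
\caption{One attempt to produce a hyperedge together with its output bit.}
\label{fig:trial}
\end{figure}

\begin{lemma}\label{lem:transfer}
Suppose that $P$ has an affine encoding and that $K^2\le n$. There is a randomized circuit of size $\poly(n,m)$ that takes $N=9mdq^{12}$ samples and has the following property, up to error $O(m2^{-d})$ in total variation. It maps bounded-noise samples to $(S_i,P(x_{S_i}))_{i\le m}$, and it maps uniform samples to $(S_i,b_i)_{i\le m}$.
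\end{lemma}

\begin{proof}
Draw one uniform mask $y$. For each of the $m$ outputs, run the algorithm of Figure \ref{fig:trial} up to $3dq^{12}$ times and keep the first accepted pair. We analyze a single trial with $y$ and $s$ fixed.

Suppose that the samples are bounded-noise samples. Then $A_0s=b+e$, where $e\sim\chi^{\otimes3}$ is independent of $A_0$. Since $H$ is invertible, $HA_0$ is uniform and independent of $(c,H,e)$. Hence the outcome of Step 2 is also independent of $(c,H,e)$. A uniform tuple has distinct entries with probability at least $1/2$. By (E3), the trial therefore reaches Step 3 with probability at least $q^{-9}/3$, and in that event $S$ is within $O(2^{-d})$ of a uniform hyperedge. Put
\[
u(S)=A(S)s+\kappa(S)=Hb+He+\kappa(S).
\]
Step 3 accepts exactly when $u(S)=c+He$. By Theorem \ref{thm:cover}, this has conditional probability $q^{-3}$ for every value of $S$. So acceptance does not change the law of $S$. On acceptance, (E2) gives
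\[
F(c)=F(c+He)=F(u(S))=P(x(s)_S).
\]

Suppose instead that the samples are uniform. Step 2 behaves as before, and $b$ is uniform and independent of $(S,c,H)$. Step 3 accepts with conditional probability $q^{-3}$ for every value of $(S,c,H)$. Thus $S$ has the same law as before, and $F(c)$ is a uniform bit independent of $S$.

In both cases a trial accepts with probability at least $q^{-12}/3$. So some output is missing with probability at most $me^{-d}$. Given $(y,s)$, the accepted pairs are independent, and their hyperedges are jointly within $O(m2^{-d})$ of uniform. Finally, the seed $x(s)$ is uniform by (E1).
\end{proof}

\subsection{An Affine Encoding over $\ZZ_q$}\label{sec:word}

\begin{lemma}\label{lem:word}
The predicate $P_{\rm word}$ has an affine encoding for uniform $s\in\ZZ_q^d$.
\end{lemma}

\begin{proof}
Let $R=n/q^\ell\ge q^\ell$ and $j=\lceil d/\ell\rceil$, so that $w'=4j$. Identify $[n]$ with $[R]\times\ZZ_q^\ell$. Given matrices $G_1,\dots,G_R\in\ZZ_q^{d\times\ell}$, call $(\alpha_1,\dots,\alpha_{4j})\in[R]^{4j}$ \emph{good} if $\Gamma=[G_{\alpha_1}|\cdots|G_{\alpha_{4j}}]$ has rank $d$ modulo $2$.

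Choose the matrices and the tuple uniformly at random. Since $16j\le q/2$, the tuple has fewer than $2j$ distinct entries with probability at most
\[
\binom{4j}{2j}\Big(\frac{4j}{R}\Big)^{2j}\le\Big(\frac{16j}{R}\Big)^{2j}\le2^{-2j\ell}\le2^{-2d}.
\]
Otherwise $\Gamma$ contains $2j\ell\ge2d$ independent uniform columns, and it fails to have rank $d$ modulo $2$ with probability at most $2^{-d}$. We may therefore fix matrices for which all but a $2^{1-d}$ fraction of the tuples are good.

For $v=(\alpha,g)$, put $a_v=G_\alpha g$ and $x(s)_v=y_v+\ip{a_v,s}$. This gives (E1). For $S=(v_{i,p})$, let the $i$th row of $A(S)$ be $\sum_pa_{v_{i,p}}$, and let $\kappa(S)_i=\sum_py_{v_{i,p}}$. This gives (E2).

The procedure $\Pre$ treats the three rows separately. On a row $a$, it draws a uniform tuple $(\alpha_p)$ and fails unless the tuple is good. If it is good, then $\Gamma$ is a surjective homomorphism onto $\ZZ_q^d$. The procedure draws a uniform solution $(g_p)$ of $\sum_pG_{\alpha_p}g_p=a$ by linear algebra and returns $v_p=(\alpha_p,g_p)$. When $a$ is uniform, so is $(g_p)$. Hence $\Pre$ succeeds with probability at least $1-6\cdot2^{-d}$, and its output is uniform on a subset of $[n]^K$ of at least this density. This gives (E3).
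\end{proof}

\subsection{An Affine Encoding over $\{0,1\}$}\label{sec:bit}

\begin{lemma}\label{lem:bit}
The predicate $P_{\rm bit}$ has an affine encoding for binary $s\in\{0,1\}^k$.
\end{lemma}

\begin{proof}
Fix a map $j:[n]\to[k]$ whose fibers have equal size, and put
\[
x(s)_v=y_v\oplus s_{j(v)}=y_v+(1-2y_v)s_{j(v)}.
\]
This gives (E1). Consider the entries $(v_{l,p})$ of $S$ that belong to one of the three sums, and set
\[
\Delta_l=\sum_{p=1}^w(1-2y_{v_{l,p}})\,\ee_{j(v_{l,p})}\in\ZZ^k .
\]
Let the corresponding row of $A(S)$ be $\sum_l2^l\Delta_l$, and let the corresponding entry of $\kappa(S)$ be $\sum_{l,p}2^ly_{v_{l,p}}$. This gives (E2).

For uniform positions, $\Delta_l\bmod2$ is the parity vector of $w$ balls thrown into $k$ bins, whatever $y$ is. Let $\rho(\pi)$ be the probability that it equals $\pi\in\{0,1\}^k$. By Fourier inversion, symmetry under complementing $\xi$, and $w\ge k\ln k$,
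\begin{equation}\label{eq:parity}
2^k\rho(\pi)=\sum_{\xi\in\{0,1\}^k}(-1)^{\ip{\xi,\pi}}\Big(1-\frac{2|\xi|}{k}\Big)^w\le2\big(1+e^{-2w/k}\big)^k\le6 .
\end{equation}
Grouping the terms by $|\xi|$ and $\ip{\xi,\pi}$ evaluates this formula in time $\poly(k)$, for any number of balls up to $w$. We can therefore sample the positions one at a time conditionally on their parity vector.

On a row $a\in\ZZ_q^k$, the procedure $\Pre$ does the following for $l=0,\dots,r-1$. By induction, $a-\sum_{l'<l}2^{l'}\Delta_{l'}$ is divisible by $2^l$. Let $\pi_l$ be the quotient modulo $2$. Continue with probability $2^k\rho(\pi_l)/6$, and fail otherwise. If continuing, draw $(v_{l,p})_p$ uniformly subject to $\Delta_l\equiv\pi_l\pmod2$. At the end, $\sum_l2^l\Delta_l=a$.

A given tuple $(v_{l,p})$ can be returned on exactly one input $a$. For uniform $a$, it is returned with probability
\[
q^{-k}\prod_{l=0}^{r-1}\frac{2^k\rho(\pi_l)}{6}\cdot\frac{n^{-w}}{\rho(\pi_l)}=6^{-r}n^{-rw}.
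\]
So the output is exactly uniform, and each row succeeds with probability $6^{-r}\ge q^{-3}$. This gives (E3).
\end{proof}

\subsection{Proofs of Theorems \ref{thm:bit} and \ref{thm:word}}

\begin{proof}
The bounds on the locality follow from $r=O(\log d)$, $k=O(d\log d)$ and $\ell=\Theta(\log n/r)$. Both predicates have $K\le q\le\sqrt n$, and both have affine encodings by Lemmas \ref{lem:word} and \ref{lem:bit}.

Suppose that a circuit of size $T^\gamma$ has advantage more than $T^{-\gamma}$ against either generator, and compose it with the reduction of Lemma \ref{lem:transfer}. Since $d\le q\le n\le T^\gamma$, the result has size $T^{O(\gamma)}$ and uses $N=T^{O(\gamma)}$ samples. It distinguishes bounded-noise samples from uniform with advantage at least $T^{-\gamma}-O(m2^{-d})$. As $T\le2^d$, this contradicts Lemma \ref{lem:bounded} once $\gamma$ is a small enough constant.
\end{proof}

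\section{Exact Noise Removal Modulo a Power of Two}\label{sec:cover}

This section proves Theorem \ref{thm:cover}. We record three properties of $\chi$, which are immediate from its definition.
\begin{enumerate}
\item[(N1)] The distribution $\chi$ is uniform modulo $M$.
\item[(N2)] Its support lies in $[-3M/4,3M/4)$.
\item[(N3)] For each of the $M/2$ integers $e\in[-M/4,M/4)$, we have $\chi(e)=1/M$ and $\chi(e\pm M)=0$.
\end{enumerate}

Let $Q(u)=2u^2+u$ and $\theta(u)=Q(u)/q\in\RR/\ZZ$. The map $Q$ permutes $\ZZ_q$, because $Q(u)-Q(u')$ is an odd multiple of $u-u'$. The \emph{color classes} $\phi^{-1}(0)$ and $\phi^{-1}(1)$ are the preimages under $\theta$ of $[0,1/2)$ and $[1/2,1)$. Since $Q(u+q/2)=Q(u)+q/2$, adding $q/2$ exchanges the classes. Consequently, each class contains exactly half of every coset of $M\ZZ_q$, and $F$ is balanced.

Below, $h$ always denotes an odd element of $\ZZ_q$. The \emph{kernel} $K_{c,h}$ is the probability mass function of $c+he$ for $e\sim\chi$. It is \emph{monochromatic} if its support lies in one color class. Define $K_{c,H}$ on $\ZZ_q^3$ in the same way. We have
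\begin{equation}\label{eq:parabola}
\theta(c+he)=\theta(c)+\lambda(c,h)\,e+\delta(h)\,e^2,\qquad\lambda(c,h)=\frac{(4c+1)h}{q},\quad\delta(h)=\frac{2h^2}{q}.
\end{equation}

\subsection{An Approximate Decomposition in One Dimension}

We first show that the slope and the curvature in \eqref{eq:parabola} can be prescribed almost freely.

\begin{lemma}\label{lem:equi}
Let $c\in\ZZ_q$, let $e$ be an integer with $|e|<M$, and let $I,J\subset\RR/\ZZ$ be arcs. For uniform odd $h$,
\[
\PP\big[\lambda(c-he,h)\in I,\ \delta(h)\in J\big]=|I||J|+O(M^{-31}).
\]
\end{lemma}

\begin{proof}
We have $\lambda(c-he,h)=((4c+1)h-4eh^2)/q$. Let $L=\lfloor q^{1/4}\rfloor$. By the Erd\H{o}s--Tur\'an--Koksma inequality \cite{DT97}, the error is at most a constant times
\[
\frac1L+\sum_{0<\max(|a|,|b|)\le L}\frac{|Z(a,b)|}{\max(1,|a|)\max(1,|b|)},\qquad Z(a,b)=\EE_h\exp\Big(2\pi i\,\frac{a(4c+1)h+2b'h^2}{q}\Big),
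\]
where $b'=b-2ea$. If $b'=0$, then $0<|a|<q/2$ and $Z(a,b)=0$. Otherwise write $h=2x+1$ with $x$ uniform in $\ZZ_q$. The numerator becomes a quadratic in $x$ with leading coefficient $8b'$. Squaring and differencing gives
\[
|Z(a,b)|^2\le\PP_{z\in\ZZ_q}[16b'z=0]\le16|b'|/q=O(ML/q).
\]
The error is therefore $O(q^{-1/4}+M^{1/2}q^{-3/8}\log^2q)=O(Mq^{-1/4})=O(M^{-31})$.
\end{proof}

\begin{lemma}\label{lem:approx}
There is a nonnegative combination $\mu$ of monochromatic kernels such that $\mu(u)=1+O(M^{-5})$ for all $u\in\ZZ_q$.
\end{lemma}

\begin{proof}
Let $\epsilon=M^{-13}$ and $\eta=2\epsilon M^2$. Let $B_\tau$ be the set of $u$ for which $\theta(u)$ is within $\tau$ of $\{0,1/2\}$. We cover the points outside $B_{2\eta}$ first, and then the points of $B_{2\eta}$.

Call $(c,h)$ \emph{flat} if $\|\lambda(c,h)\|\le\epsilon$ and $\|\delta(h)\|\le\epsilon$. On the support of a flat kernel, $\theta$ stays within $\eta$ of $\theta(c)$. The kernel is therefore monochromatic if $c\notin B_\eta$. Give each flat kernel with $c\notin B_\eta$ the weight $1/(2q\epsilon^2)$, and let $\mu_1$ be the weighted sum:
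\[
\mu_1(u)=\frac1{2q\epsilon^2}\sum_e\chi(e)\cdot\#\{h:(u-he,h)\text{ is flat and }u-he\notin B_\eta\}.
\]
By Lemma \ref{lem:equi}, the number of $h$ with $(u-he,h)$ flat is $2q\epsilon^2(1+O(M^{-5}))$. If $u\notin B_{2\eta}$, flatness implies $u-he\notin B_\eta$. Hence $\mu_1\le1+O(M^{-5})$ everywhere, and $\mu_1\ge1-O(M^{-5})$ outside $B_{2\eta}$.

Now let $c\in B_{2\eta}$ and $V=1/(16M^2)$. If $\theta(c)\bmod\frac12$ lies in $[0,1/4)$, call $h$ \emph{inward} for $c$ when $\|\lambda(c,h)\|\le V$ and $\delta(h)\in[2V,3V]$. Otherwise use the arc $[-3V,-2V]$ for $\delta(h)$. For $0<|e|<M$, the displacement $\lambda e+\delta e^2$ lies in $(0,1/4)$ in the first case and in $(-1/4,0)$ in the second. So $K_{c,h}$ is monochromatic for inward $h$. By Lemma \ref{lem:equi} with $e=0$, there are at least $qV^2/2$ inward $h$.

For each $c\in B_{2\eta}$, divide the weight $M\max(1-\mu_1(c),0)\le M$ equally among these kernels, and add them to $\mu_1$ to form $\mu$. Since $\chi(0)=1/M$, the terms with $e=0$ raise the value at $c$ to exactly $\max(\mu_1(c),1)$. For $0<|e|<M$, the equation $c+he=u$ has at most $M$ solutions $h$. As $|B_{2\eta}|=O(\eta q)$, the terms with $e\ne0$ add at most
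\[
|B_{2\eta}|\cdot\frac{M}{qV^2/2}\cdot M=O(\eta M^6)=O(M^{-5})
\]
at any point $u$. This proves the lemma.
\end{proof}

\subsection{Absorbing Errors with a Free Coordinate}

Fix a color class $C$. Let $\mu_C$ and $\mu_{\bar C}$ be the restrictions of $\mu$ to $C$ and to its complement. Each is a nonnegative combination of kernels. Let $\Omega_l\subset\ZZ_q^3$ be the set of points whose two coordinates other than the $l$th lie in $C$. Then $\Omega=\Omega_1\cup\Omega_2\cup\Omega_3$ is a level set of $F$. Let $\cK$ be the cone of nonnegative combinations of the kernels $K_{c,H}$ that are supported in $\Omega$.

A function on $\ZZ_q$ is \emph{balanced} if it sums to zero on every coset of $M\ZZ_q$. A function on $\ZZ_q^3$ is \emph{$l$-balanced} if it is balanced in the $l$th coordinate whenever the other two are fixed. The next lemma shows that, on balanced functions, the noise can be deconvolved at polynomial cost.

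\begin{lemma}\label{lem:deconv}
Let $\cD g(u)=\EE\,g(u+h(e'-e))$, where $h$ is uniform and odd and $e,e'\sim\chi$ are independent. For every balanced real function $\psi$ there is a balanced real function $g$ with $\cD g=\psi$ and $\|g\|_\infty\le6M\|\psi\|_\infty$.
\end{lemma}

\begin{proof}
A balanced function is a combination of characters of orders $N\ge2M$. For odd $\xi$, the average of $\exp(2\pi i\,\xi hx/N)$ over $h$ is $1$ if $x\equiv0\pmod N$, is $-1$ if $x\equiv N/2\pmod N$, and is $0$ otherwise. So $\cD$ multiplies a character of order $N$ by
\[
\tau_N=\PP[e'-e\equiv0\bmod N]-\PP[e'-e\equiv N/2\bmod N].
\]
By (N2), $|e'-e|<3M/2$. For $N\ge4M$ this gives $\tau_N=\sum_e\chi(e)^2$, which does not depend on $N$. Each residue class modulo $M$ meets the support of $\chi$ within a pair $\{e,e+M\}$, and $\tau_{2M}$ is the sum of $(\chi(e)-\chi(e+M))^2$ over these classes. By (N3), both $\tau_{2M}$ and $\tau_{4M}$ are at least $1/(2M)$.

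Let $\Pi$ be the operator that averages over cosets of $2M\ZZ_q$. It projects onto the characters of order at most $2M$. Take $g=\Pi\psi/\tau_{2M}+(\psi-\Pi\psi)/\tau_{4M}$.
\end{proof}

\begin{lemma}\label{lem:absorb}
If $f$ is $3$-balanced, is supported in $\Omega_3$, and satisfies $\|f\|_\infty\le1/(48M^3)$, then $\mu_C\otimes\mu_C\otimes\one+f\in\cK$. The same holds with the coordinates permuted.
\end{lemma}

\begin{proof}
Write $f=(\mu_C\otimes\mu_C\otimes\one)\cdot\psi$ on $\Omega_3$. Then $\psi$ is $3$-balanced, and $\|\psi\|_\infty\le2\|f\|_\infty$ by Lemma \ref{lem:approx}. It suffices to show that
\begin{equation}\label{eq:target}
(K_{c_1,h_1}\otimes K_{c_2,h_2}\otimes\one)\cdot(1+\psi)\in\cK
\end{equation}
for any two kernels supported in $C$. For $e=(e_1,e_2)$ in the support of $\chi^{\otimes2}$, let
\[
\psi_e(u)=\psi(c_1+h_1e_1,\,c_2+h_2e_2,\,u),
\]
and let $g_e$ be the solution of $\cD g_e=\psi_e$ from Lemma \ref{lem:deconv}. For $c_3\in\ZZ_q$, odd $h$ and $z\in\ZZ_q^2$, define
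\[
H=\begin{pmatrix}h_1&0&0\\0&h_2&0\\z_1&z_2&h\end{pmatrix},\qquad\omega(c_3,h,z)=\sum_{e^*}\EE_{e'\sim\chi}\,g_{e^*}\big(c_3+\ip{z,e^*}+he'\big),
\]
where $e^*$ ranges over the support of $\chi^{\otimes2}$. The matrix $H$ is invertible, and $K_{c,H}$ is supported in $\Omega_3$ for $c=(c_1,c_2,c_3)$. Also $|\omega|\le(2M)^2\cdot6M\cdot2\|f\|_\infty\le1$. Therefore
\[
J=\sum_{c_3}\EE_{h,z}\big[(1+\omega(c_3,h,z))K_{c,H}\big]\in\cK,
\]
where $h$ and $z$ are uniform. The value of $J$ at $(c_1+h_1e_1,c_2+h_2e_2,u)$ is
\[
\chi(e_1)\chi(e_2)\Big(1+\sum_{e^*}\EE_{h,z,e',e_3}\,g_{e^*}\big(u+\ip{z,e^*-e}+h(e'-e_3)\big)\Big),
\]
with $e_3\sim\chi$. The term $e^*=e$ equals $\cD g_e(u)=\psi_e(u)$. If $e^*\ne e$, then $e^*-e$ has a nonzero coordinate of absolute value less than $2M$. In that case $\ip{z,e^*-e}$ is uniform on a subgroup containing $M\ZZ_q$, and the term vanishes because $g_{e^*}$ is balanced. So $J$ is the function in \eqref{eq:target}.
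\end{proof}

\begin{lemma}\label{lem:split}
Suppose that $f$ is supported in $\Omega$ and sums to zero on every coset of $(M\ZZ_q)^3$. Then $f=f_1+f_2+f_3$, where $f_l$ is $l$-balanced, is supported in $\Omega_l$, and satisfies $\|f_l\|_\infty=O(\|f\|_\infty)$.
\end{lemma}

\begin{proof}
Let $E_l$ be the operator that averages the $l$th coordinate over cosets of $M\ZZ_q$ and then multiplies by $2\cdot\one\{u_l\in C\}$. Since $C$ contains half of every coset, $g-E_lg$ is $l$-balanced for every $g$. Also $\|E_lg\|_\infty\le2\|g\|_\infty$, and $E_l$ maps functions supported in $\Omega_l$ to functions supported in $C^3$.

Let $g_l$ be the restriction of $f$ to $\Omega_l\setminus C^3$, and let $f'=f-\sum_l(g_l-E_lg_l)$. Then $f'$ is supported in $C^3$ and sums to zero on every coset of $(M\ZZ_q)^3$. Hence $E_3E_2E_1f'=0$, and
\[
f'=(f'-E_1f')+(E_1f'-E_2E_1f')+(E_2E_1f'-E_3E_2E_1f').
\]
The $l$th bracket is $l$-balanced and is supported in $C^3$. Let $f_l$ be its sum with $g_l-E_lg_l$.
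\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}

\begin{proof}
We show that $\one_\Omega\in\cK$. Let
\[
g_3=\tfrac13\,\mu_C\otimes\mu_C\otimes\one+\tfrac23\,\mu_C\otimes\mu_C\otimes\mu_{\bar C},
\]
let $g_1$ and $g_2$ be obtained by moving the last factor to the first and second positions, and let $g=g_1+g_2+g_3$. The first term of $g_3$ is in $\cK$ by Lemma \ref{lem:absorb} with $f=0$. The second is a nonnegative combination of kernels with diagonal $H$ that are supported in $\Omega_3$. So $g\in\cK$.

On $C^3$, each $g_l$ equals $1/3+O(M^{-5})$. On $\Omega_l\setminus C^3$, the function $g_l$ equals $1+O(M^{-5})$ and the other two vanish. Hence $g=1+O(M^{-5})$ on $\Omega$. Let $\bar g=1+O(M^{-5})$ be the average of $g$ over $\Omega$, and let $f=\bar g\one_\Omega-g$.

By (N1) and the invertibility of $H$, every kernel gives equal mass to all cosets of $(M\ZZ_q)^3$. The same is true of $\one_\Omega$, since $C$ contains half of every coset of $M\ZZ_q$. As $f$ has total sum zero, it sums to zero on each coset. Lemma \ref{lem:split} gives $f=f_1+f_2+f_3$ with $\|f_l\|_\infty=O(M^{-5})$. For large $M$, Lemma \ref{lem:absorb} applies to $3f_l$ and shows that $g_l+f_l\in\cK$. Summing over $l$ gives $\bar g\one_\Omega\in\cK$, and so $\one_\Omega\in\cK$.

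Apply this to both color classes and add the results. The constant function $q^{-3}$ is then a nonnegative combination of kernels $K_{c,H}$, with $F$ constant on the support of each. The weights sum to one, and we take them as $\Lambda$. The support of $K_{c,H}$ contains $c$ because $\chi(0)>0$. Thus $c+He$ is uniform and $F(c+He)=F(c)$. Since $F$ is balanced, $F(c)$ is a uniform bit.
\end{proof}

\section{Extensions and Open Problems}\label{sec:open}

\paragraph{Constant Locality} It remains open whether LWE implies a generator with polynomial stretch in $\mathsf{NC}^0$. By the entropy count in Section \ref{sec:statements}, a proof cannot store an independent uniform LWE sample in each hyperedge. It would presumably have to use the fact that the number of outputs is far below $n^{K/2}$.

\paragraph{Logarithmic Locality for Boolean Seeds} Theorem \ref{thm:bit} exceeds locality $O(\log n)$ by a $\poly(\log\log n)$ factor. Removing this factor would give predicates whose truth tables have polynomial size.

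\paragraph{Other Predicates} Our proof applies to any predicate with an affine encoding, and $F$ can be replaced by any function for which Theorem \ref{thm:cover} holds. It says nothing about XOR-MAJ or about a random predicate.

\appendix

\section{Proof of Lemma \ref{lem:bounded}}\label{app:binary}

For case (i), round the last coordinate of each $\LWE_d$ sample down to an integer. This maps uniform samples to uniform samples. The integer noise exceeds $M/4$ in absolute value with probability at most $2^{-d}$. Let $\chi_0$ be its law conditioned on not doing so. The advantage is at most $1/T+N2^{-d}=O(N/T)$.

For case (ii) we follow \cite{Mic18}. Increasing the dimension or the Gaussian width keeps LWE hard, since one can append known secret coordinates or add noise. All the reductions below have size $t+\poly(N,d)\le T$.

Draw $s$ of weight $k/2$ and a uniform matrix $G\in\ZZ_q^{k\times(d+1)}$. Consider $N$ samples of the form
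\begin{equation}\label{eq:lossy}
(z,\beta)=\big(Gv+e,\ \ip{G^\top s,v}+e'\big)\in\RR_q^k\times\RR_q,
\end{equation}
where each sample has its own uniform $v\in\ZZ_q^{d+1}$, $e\sim\cN(0,4\sigma^2I_k)$ and $e'\sim\cN(0,\sigma^2)$.

\paragraph{These samples look uniform} The family $s\mapsto G^\top s$ is universal on $\{0,1\}^k$, and $\binom{k}{k/2}\ge2^{k/2}\ge4^dq^{d+1}$. By the leftover hash lemma, we may replace $G^\top s$ by an independent uniform vector at cost $2^{-d}$. The pairs $(v,\beta)$ are then LWE samples, so we may replace all the $\beta$ by uniform values at cost $1/T$. Each pair $(G,z)$ consists of $k$ LWE samples with secret $v$. By $N$ hybrid steps, we may replace all the $z$ by uniform vectors at cost $N/T$.

\paragraph{These samples look like samples with secret $s$} Fix $s$, with support $j_1<\dots<j_{k/2}$. Let $W$ be the $k\times(k-1)$ matrix whose columns are $\ee_j$ for $j$ outside the support and $\ee_{j_i}-\ee_{j_{i+1}}$ for $i<k/2$. These columns span $s^\perp$, the operator norm of $W$ is at most $2$, and $U=[\ee_{j_1}|W]$ is unimodular with $s^\top U=(1,0,\dots,0)$.

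The matrix $U^{-1}G$ is uniform, and its first row is $s^\top G$. Except with probability $2^{-d}$, this row has an odd entry. After a change of basis of $\ZZ_q^{d+1}$ depending only on this row, we may assume that it is $(1,0,\dots,0)$. The vectors $v$ and the other rows remain uniform. Write $v=(v_0,v')$, and write the other rows as $[g|G']$, with $G'\in\ZZ_q^{(k-1)\times d}$.

Let $\Pi$ be the orthogonal projection onto $s^\perp$. Since $4\Pi-WW^\top$ is positive semidefinite, we may write $e=(2\zeta/k)s+Wf+f'$ with independent
\[
\zeta\sim\cN(0,2k\sigma^2),\qquad f\sim\cN(0,\sigma^2I_{k-1}),\qquad f'\sim\cN\big(0,\sigma^2(4\Pi-WW^\top)\big).
\]
Then \eqref{eq:lossy} becomes
\[
z=v_0\ee_{j_1}+(2\zeta/k)s+f'+W\big(gv_0+(G'v'+f)\big),\qquad\beta=v_0+e'.
\]
The pair $(G',G'v'+f)$ consists of $\LWE_d$ samples with secret $v'$, and neither $v'$ nor $f$ appears elsewhere. At cost $N/T$, we may replace each $G'v'+f$ by an independent uniform element of $\RR_q^{k-1}$. Because $U$ is unimodular and $f'\in s^\perp$, the vector $z$ is now uniform subject to $\ip{z,s}=v_0+\zeta$.

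Put $\nu=\zeta-e'\sim\cN(0,(2k+1)\sigma^2)$, so that $\ip{z,s}=\beta+\nu$. Given $\nu$, the variable $e'$ is Gaussian with variance at least $\sigma^2/2=2d$. By its Fourier series, $e'\bmod1$ is then within $2^{-d}$ of uniform. Hence $\beta=v_0+e'$ is within $2^{-d}$ of uniform on $\RR_q$ given $\nu$. Up to error $2^{-d}$ per sample, $z$ is therefore uniform and $\beta=\ip{z,s}-\nu$, with $\nu$ independent of $z$.

\paragraph{Rounding} Let $a=\lfloor z\rfloor$ and $b=\lfloor\beta\rfloor$. This maps uniform samples to uniform samples. In the distribution just obtained, $z-a$ is uniform on $[0,1)^k$ and independent of $a$. So $\ip{a,s}=b+e_0$, where
\[
e_0=-\big\lfloor\ip{z-a,s}-\nu\big\rfloor
\]
is independent of $a$. Its law does not depend on $s$, because the weight of $s$ is fixed. Except with probability $2e^{-d}$, we have $|e_0|\le k+\sigma\sqrt{2d(2k+1)}\le M/4$. Let $\chi_0$ be the law of $e_0$ conditioned on $|e_0|\le M/4$. The total cost of all the steps is $O(N/T+N2^{-d})=O(N/T)$. \qed

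\end{document}
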